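\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\sa}{\mathsf a}

\title{Trivial Low-Energy States for High-Girth\\ and Sparse Random Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The NLTS theorem provides local Hamiltonians none of whose low-energy states can be prepared in constant depth. Sparse random Hamiltonians have been conjectured to share this property. We prove that they do not, and that their local geometry alone is responsible. For every locality, local dimension and $\eps>0$, there is a constant $D$ such that every local Hamiltonian whose factor graph has girth at least $D$ has a depth-$D$ state within $\eps$ of its ground energy density. The terms need not commute, and nothing is assumed about frustration, spectral gap or degree. The same conclusion holds for bounded-range interactions on bounded-degree graphs with few short cycles. Consequently, approximating the ground energy of high-girth Hamiltonians is in $\mathsf{NP}$, and any quantum PCP must use short cycles unless $\mathsf{QMA}=\mathsf{NP}$. This removes the commutativity assumption from the low-energy form of a theorem of Hastings, and disproves a conjecture of Al-Ghattas and Gamarnik on diluted quantum spin glasses.

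In our circuit, every vertex prepares a private copy of a thermal phase on the universal cover. Neighboring copies then exchange half-trees, under a Hamiltonian for which their joint state is already in equilibrium.
\end{abstract}

\tableofcontents

\section{Introduction}

Which local Hamiltonians have low-energy states with a useful classical description? The quantum PCP conjecture \cite{AAV13} predicts that some do not, even when a constant error per term is allowed. The most basic description to rule out is a shallow circuit, since the energy of its output can be computed classically.

\begin{definition}[Trivial states and NLTS \cite{FH14}]
A state of $n$ qudits of dimension $q$ is \emph{$D$-trivial} if it is obtained from an all-zeros state by a depth-$D$ circuit of two-qudit gates, after discarding ancillas. A family of Hamiltonians, each an average of local terms of norm at most $1$, is \emph{NLTS} if for some $\eps>0$ and every $D$, its large members have no $D$-trivial state of energy at most $\lmin+\eps$.
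\end{definition}

NLTS Hamiltonians exist \cite{ABN23}. Kocurek and Nirkhe \cite{KN25} showed that they can at the same time be $\mathsf{NP}$-hard to approximate and hard for non-commutative Sum-of-Squares. These examples come from quantum codes and have commuting terms. As argued in \cite{KN25}, further progress calls for non-commuting examples, and random Hamiltonians are the first place to look.

The classical theory encourages this. Sparse random constraint satisfaction problems (CSPs) are the standard hard instances for Sum-of-Squares. Moreover, any CSP can be given large girth at a small change in value, by replacing variables with clouds and sampling constraints between the clouds. Random graphs are also expanders, so they cannot be cut into small pieces, and at bounded degree product states need not come close to the ground energy. In this work we show that such graphs nevertheless never support NLTS.

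\subsection{Main results}

\subsubsection*{Trivial states at high girth}

Let $H=\frac1{|\mathcal H|}\sum_{C\in\mathcal H}h_C$, where $h_C$ is Hermitian, acts on a set $C$ of at most $k$ qudits, and satisfies $\|h_C\|\le1$. The \emph{factor graph} of $H$ joins each term to the qudits it acts on.

\begin{theorem}[No NLTS at high girth]\label{thm:girth}
For all $k,q$ and $\eps>0$ there is a $D$ such that every such $H$ whose factor graph has girth at least $D$ has a $D$-trivial state $\rho$ with $\tr(H\rho)\le\lmin(H)+\eps$.
\end{theorem}

We derive this from a version that allows a few short cycles, and terms that overlap in many qudits. Write $B_r(v)$ for the ball of radius $r$ around $v$. A graph is \emph{$D$-tree-like} if $B_D(v)$ is a tree for all but a $1/D$ fraction of its vertices.

\begin{theorem}[No NLTS on locally tree-like graphs]\label{thm:tree}
For all $q,d,r$ and $\eps>0$ there is a $D$ with the following property. Let $G$ be a $D$-tree-like graph of maximum degree $d$, with a qudit at each of its $n$ vertices. Let $H=\frac1n\sum_vh_v$, where $h_v$ is Hermitian, acts on $B_r(v)$, and satisfies $\|h_v\|\le1$. Then some $D$-trivial state $\rho$ has $\tr(H\rho)\le\lmin(H)+\eps$.
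\end{theorem}

By duality, this is a statement about all quantum states.

\begin{corollary}[Local marginals]\label{cor:marginals}
For $G$ and $D$ as in Theorem~\ref{thm:tree}, and every state $\rho$ on $G$, there is a mixture $\sigma$ of $D$-trivial states with $\frac1n\sum_v\|\rho_{B_r(v)}-\sigma_{B_r(v)}\|_1\le\eps$.
\end{corollary}

\subsubsection*{A restriction on quantum PCPs}

\begin{corollary}[Classical witnesses]\label{cor:np}
For all $k,q$ and $\eps>0$ there is a $D$ such that distinguishing $\lmin(H)\le a$ from $\lmin(H)\ge a+\eps$ is in $\mathsf{NP}$ for $k$-local Hamiltonians whose factor graph has girth at least $D$. The same holds in the setting of Theorem~\ref{thm:tree}.
\end{corollary}

In particular, a quantum analogue of the classical girth-increasing reduction would refute the quantum PCP conjecture, unless $\mathsf{QMA}$ has classical witnesses.

\subsubsection*{Random Hamiltonians}

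\begin{corollary}[Sparse random Hamiltonians are not NLTS]\label{cor:random}
Fix $k,q,\zeta$ and $\eps>0$. There is a $D$ such that, in each of the following models, with probability $1-o(1)$ some $D$-trivial state is within $\eps$ of the optimal energy per term.
\begin{enumerate}
\item The supports are $(\zeta+o(1))n$ uniformly random $k$-sets, and the terms are arbitrary of norm at most $1$. This includes random quantum $k$-SAT and Quantum Max-Cut.
\item The supports are as above, and each term is a combination of Pauli operators with independent standard Gaussian coefficients.
\item The instance is a random Hamiltonian $k$-XOR instance in the sense of \cite{KN25}, with any number of terms.
\end{enumerate}
\end{corollary}

The second model is the diluted quantum spin glass. Al-Ghattas and Gamarnik \cite{AG26} proved that, for large $k$ and each fixed depth, circuits of that depth miss its ground energy once $\zeta$ is large enough. They conjectured that depth $\Omega(\log n)$ is necessary for every sufficiently large constant $\zeta$ \cite[Section 1.3]{AG26}. Corollary~\ref{cor:random} disproves this conjecture, so the order of quantifiers in their theorem cannot be reversed.

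Our proof uses compactness and gives no explicit bound on $D$. It uses ancillas, as do the lower bounds in \cite{ABN23,AG26}. It shows that the circuit exists and does not find it, a task that is hard already for classical CSPs.

\subsection{Proof overview}

\subsubsection*{Exchanging half-trees}

Seen from a typical vertex, a low-temperature Gibbs state on $G$ is a mixture of pure phases on the infinite tree. Suppose we have chosen one such phase $\omega$, consistently across $G$. Every vertex $v$ can prepare, in its own ancillas, a private copy of $\omega$ on a large ball. One site of this copy is the output qudit at $v$. These outputs are not yet correlated.

If the interaction across an edge $uw$ is turned off, a pure phase becomes a product across that edge. So we could turn the edge off slowly in the copies held by $u$ and $w$, exchange two halves, and turn it on again. We would again have two copies of $\omega$, and the outputs at $u$ and $w$ would lie in the same one. We would like to do this at every edge.

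The difficulty is the accumulation of errors. Within time $\tau$ an error can spread to $e^{\Theta(\tau)}$ sites of a tree, while no rate is available for the adiabatic approximation. Once the copies have drifted from $\omega$, nothing guarantees that later exchanges work.

\subsubsection*{Exchanges in equilibrium}

We make the exchange part of a time-independent Hamiltonian. The strength of each edge is controlled by a quantum particle on a long ring, which we call a \emph{piston}. Two copies of the system can share one piston, which turns their edges off, changes the pairing of the halves, and turns the edges back on. The piston handles one copy at a time. As a result, the Gibbs state of the shared system looks like $\omega$ from each of the four halves, with error $\ell^{-\Omega(\ell)}$, where $\ell$ is the length scale of the ring (Lemma~\ref{lem:insert}).

The exchange takes time $O(\ell)$, so this error survives amplification by $e^{O(\ell)}$. Gibbs states are stationary, so there is no other drift. Adiabaticity is now needed only to show that most pistons complete their trip (Lemma~\ref{lem:flip}). A piston that fails costs a bounded amount of energy and harms no other edge. Finally, in equilibrium most pistons are far from the region where they act. Across these pistons the Gibbs state is a product, which lets us assemble it from private copies.

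Two more ingredients are needed. Adiabaticity requires time averages to converge, which we force with weak reservoirs. We must also choose $\omega$ consistently on a finite graph. For this we add weak random fields, hold their values in superposition, and read off all time averages at once from the conjugate momenta. The required scale $\ell$ depends on $\omega$, and $\omega$ depends on the pistons. To avoid this circularity we install pistons of infinitely many scales at the outset, which is why we use the language of KMS states.

\subsection{Related work}

\paragraph{Geometries that exclude NLTS.}
Bravyi and Vyalyi \cite{BV05} treated commuting two-body Hamiltonians. The closest predecessor of our work is due to Hastings \cite{Has13}, who constructed exact trivial ground states for commuting Hamiltonians of bounded range on high-girth graphs. Aharonov and Eldar \cite{AE13} treated commuting Hamiltonians on very good local expanders. These proofs decompose commuting algebras, and have no counterpart for general terms. Without commutativity, Brand\~ao and Harrow \cite{BH13} gave product-state approximations at high degree. We use their conditioning argument to reduce Theorem~\ref{thm:girth} to bounded degree. Trivial Gibbs states are known in one dimension \cite{PSBM26} and at high temperature \cite{KYL26}.

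\paragraph{Lower bounds for low-energy states.}
Code-based lower bounds \cite{ABN23,KN25,WHLL26} are consistent with our results, because an $X$-check and a $Z$-check that overlap create a $4$-cycle. Lower bounds for quantum spin glasses appear in \cite{AG26,AGK26}. Anschuetz, Gamarnik and Kiani \cite{AGK23} obtained the weaker combinatorial NLTS property from random $k$-SAT, and conjectured full NLTS for their construction. Theorem~\ref{thm:tree} excludes this for any construction with bounded degree, range and term norms on a sparse random factor graph.

\paragraph{Local processes on trees.}
A classical relative of our problem asks which extremal Gibbs measures on trees are factors of i.i.d.\ \cite{Lyo17,NSZ22}. The threshold for the free Ising model was recently determined in \cite{Ope26}. We use no results from this line of work.

\paragraph{Sources of the techniques.}
A particle that drives a process autonomously goes back to Feynman's clock \cite{Fey86}. Using slow switching inside an equilibrium-preserving move is the idea of nonequilibrium candidate Monte Carlo \cite{NCMC11}. Our reservoir argument adapts the scattering approach to return to equilibrium \cite{Rob73}. Random fields are a standard regularization of Gibbs states \cite{AW90}, and our readout is a von Neumann pointer measurement.

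\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects background and introduces pistons. Section~\ref{sec:phases} passes from finite graphs to pure phases on the tree. Section~\ref{sec:prepare} prepares a pure phase in constant time. Section~\ref{sec:main} proves the results stated above.

\section{Preliminaries}\label{sec:prelim}

\subsection{KMS states}

A \emph{thermal system} is a unital separable $C^*$-algebra $\mathcal A$ with strongly continuous dynamics $\alpha_t=e^{t\delta}$ and a KMS state $\psi$ at inverse temperature $1$. In finite dimensions, $\delta=i[H,\cdot]$ and $\psi\propto\tr(e^{-H}\,\cdot)$.

In the GNS representation, $\psi$ is given by a vector $\Omega$ that is cyclic and separating for $\mathcal M=\mathcal A''$. The dynamics is implemented by $e^{it\mathcal L}$, where $\mathcal L\Omega=0$. If $X$ is entire for $\alpha$, then $X\Omega=X'\Omega$ for some $X'\in\mathcal M'$ of norm $\|\alpha_{i/2}(X^*)\|$. We write
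\[
\|X\|_\psi=\|X\Omega\|,\qquad \overline X_t=\frac1t\int_0^t\alpha_s(X)\,ds .
\]

\begin{fact}[Bounded perturbations; {\cite{Ara73}, \cite[Section 5.4.1]{BR97}, \cite{DJP03}}]\label{fact:pert}
For $V=V^*\in\mathcal A$, let $\psi^V$ be the positive functional given by the vector
\[
\Omega^V=e^{-(\mathcal L+V)/2}\Omega=\sum_{n\ge0}(-1)^n\int_{t_i\ge0,\ \sum t_i\le1/2}e^{-t_1\mathcal L}V\cdots e^{-t_n\mathcal L}V\Omega\,dt .
\]
With operators $V_1,\dots,V_n$ in place of $V$, the integrand has norm at most $\prod\|V_i\|$. The normalization $[\psi^V]$ is a KMS state for $\delta+i[V,\cdot]$ with the same von Neumann algebra, and it minimizes $\rho(V)+S(\rho\|\psi)$ over states $\rho$. Moreover,
\[
(\Omega^V)^W=\Omega^{V+W},\qquad |\log\psi^V(1)|\le\|V\|,\qquad \tfrac d{ds}\log\psi^{sV}(1)=-[\psi^{sV}](V).
\]
\end{fact}

When we add or delete terms, we always change the state according to Fact~\ref{fact:pert}. Terms of total norm $\eta\le1$ change it by $O(\eta)$ in norm.

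\begin{fact}[Pure phases; {\cite[Theorem 5.3.30]{BR97}}]\label{fact:factor}
The KMS states form a simplex whose extreme points are the factor states, those for which $\mathcal M$ has trivial center. Hence a factor KMS state for a product dynamics on $\mathcal A_1\otimes\mathcal A_2$ is a product of factor KMS states.
\end{fact}

To see the second claim, note that the restriction to $\mathcal A_1$ is a factor KMS state. For $Y\ge0$ in $\mathcal A_2$, the functional $\psi(\cdot\otimes Y)$ is KMS and is dominated by a multiple of this restriction, so the two are proportional.

\subsection{Locality of time evolution}

\begin{fact}[Lieb--Robinson bounds; {\cite[Section 6.2.1]{BR97}, \cite{NSY19}}]\label{fact:lr}
Consider arbitrary on-site dynamics, together with bounded terms $\Phi_S$ on connected sets $S$ such that $\sup_v\sum_{S\ni v}\|\Phi_S\|e^{|S|}<\infty$. Let $X$ be a local contraction. Let $\alpha^\Lambda$ be the dynamics using only the terms inside a set $\Lambda$ that contains the $L$-neighborhood of the support of $X$. Then
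\[
\|\alpha_t(X)-\alpha_t^\Lambda(X)\|+\sum_{S\not\subset\Lambda}\|[\Phi_S,\alpha^\Lambda_t(X)]\|\le Ce^{C|t|-L/2},
\]
where $C$ depends only on the supremum above and on the size of the support of $X$.
\end{fact}

\subsection{Pistons}

Let $\kappa$ be a Fej\'er mean of the function $|p|$ on $[-\pi,\pi]$, shifted so that $e^{-\kappa}$ has mean $1$. Then $|\kappa'|\le1$ and $e^{-\kappa}\le e^\pi$. Taking the order large makes $|\kappa'|$ as close to $1$ in $L^2$ as we wish. On a discrete ring, or on $\mathbb Z$, let $p$ be the momentum and put $K=\kappa(p)$. This is a hopping operator of bounded range, and its speed is close to $1$ for most momenta.

We use four \emph{letters}, which are smooth functions $\mathbb R\to[0,1]$. The letters $0$ and $1$ are constant. The letter $\up$ equals $0$ up to $1/3$, then increases strictly, and equals $1$ from $2/3$ on. Finally, $\dn=1-\up$. A cyclic word defines a ring with one block of $\ell$ sites per letter. Site $x$ of a block with letter $\sa$ has \emph{strength} $s(x)=\sa(x/\ell)$. A \emph{piston} is a particle on such a ring.

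Couple a piston to a thermal system $(\mathcal N,\psi)$ by $V=\sum_xV(x)\otimes|x\rangle\langle x|$. Representing the trace by the vector $\sum_x|x\rangle|x\rangle$ gives
\begin{equation}\label{eq:tag}
(\psi\otimes\tr)^{K+V}=\sum_x\langle\xi_x,\cdot\;\xi_x\rangle,\qquad \xi_x=e^{-(\mathcal L+K+V)/2}(\Omega\otimes|x\rangle).
\end{equation}
Thus the KMS state is a mixture indexed by a classical variable $x$, which we call the \emph{tag}. Several pistons have joint tags. By the chain rule in Fact~\ref{fact:pert}, summing over some tags gives the decomposition by the remaining ones.

\begin{lemma}[Pistons are local in imaginary time]\label{lem:piston}
Suppose $\|V(x)\|\le C$ for all $x$. The following hold with implicit constants depending on $C$ and $\kappa$.
\begin{enumerate}
\item Up to an error $\ell^{-\Omega(\ell)}$, the vector $\xi_x$ is supported within distance $\ell/6$ of $x$, and depends only on the values of $V$ there.
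\item If $\|V(x+1)-V(x)\|\le C/\ell$ for all $x$, then $\xi_x=\Omega^{V(x)}\otimes e^{-K/2}|x\rangle+O(1/\ell)$.
\end{enumerate}
The first claim also holds for the joint tags of a bounded number of pistons.
\end{lemma}

\begin{proof}
Expand $\xi_x$ by Fact~\ref{fact:pert}, and write $K$ as a finite combination of shifts. The terms of order $n$ have total norm $O(1)^n/n!$ and move the piston by $O(n)$. This proves the first claim. Replacing each $V(x')$ by $V(x)$ changes the terms of order $n$ by at most $O(1)^nn^2/(\ell\,n!)$ in total, which proves the second.
\end{proof}

\section{From Finite Graphs to Pure Phases}\label{sec:phases}

In this section and the next, $T$ is the Cayley tree of the free group on $d$ generators, with root $o$ and edges oriented by the generators. Fix $q,r,\eps$, and set
\[
b=|B_r(o)|,\qquad\beta=(2+\log q)/\eps,\qquad J=\beta b+1 .
\]
The polynomial $\kappa$ depends only on $\eps/b$ and is chosen in Lemma~\ref{lem:flip}. Constants $C,c>0$ depend only on $q,d,r,\eps$. Constants $C_j$ may also depend on an index $j$.

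\subsection{Step 1: Enlarging the system}

\paragraph{Sites.}
Enumerate as $U_1,U_2,\dots$ the rational polynomials with $U(1)=0$ and $|U'|\le J+1$ on $[0,1]$. Each site holds its qudit and, for every \emph{level} $j\ge1$, the following systems.
\begin{itemize}
\item For each outgoing edge $e$ and each $U\in\{U_1,\dots,U_j\}$, there is a piston with Hamiltonian $K+U(s)$. Its ring has word $\dn\,0^{m_0}\,\up\,1^{m_j}$ and block length $\ell_j$. We denote its strength by $s_{e,j,U}$. Here $m_0$ is a large constant, and $m_j=2^jM$ for a still larger constant $M$.
\item There is one \emph{reservoir}: the CAR algebra over $L^2(\mathbb R;\mathbb C^2)$. It is generated by self-adjoint fields with $\{\phi(f_1),\phi(f_2)\}=2\operatorname{Re}\langle f_1,f_2\rangle$. Its dynamics is $\phi(f)\mapsto\phi(f_t)$, where $f_t$ is the translate of $f$ by $t$.
\end{itemize}
Let $\varphi$ be the product of the tracial state on the qudit, the Gibbs states of the pistons, and the quasi-free KMS states of the reservoirs. In its GNS representation define the strong limits
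\[
\Theta_{e,i}=\prod_{j>i}\prod_Us_{e,j,U}.
\]
The site algebra is generated by all the tensor factors and the operators $\Theta_{e,i}$. We will have $\sum_jj/\ell_j<\infty$, so the on-site dynamics preserves this algebra and is strongly continuous on it.

An operator on $T$ is \emph{elementary} if it is a polynomial in finitely many qudit operators, piston operators, and fields with Schwartz test functions. Fix a countable set of self-adjoint elementary contractions whose span is dense among elementary operators. List it as $O_1,O_2,\dots$, with each element repeated infinitely often, so that $O_j$ acts on $B_j(o)$ and involves only levels below $j$. Choose a list $A_1,A_2,\dots$ of single-site operators in the same way. A subscript $v$ denotes the translate to $v$.

\paragraph{Terms.}
From now on $f$ and $f'$ are real unit Gaussians in the first and second components of $L^2(\mathbb R;\mathbb C^2)$. Given terms $h=(h_v)$ and fields $g=(g_{v,j})$ with $|g_{v,j}|\le1$, the interaction $\Phi(h,g)$ consists of the following terms for each $v$:
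\begin{align*}
\text{stage }0:&\qquad \beta\,h_v\prod_{e\subset B_r(v)}\Theta_{e,0},\\
\text{stage }j\ge1:&\qquad \lambda_j\,A_{v,j}\,\phi_{v,j}(f)\quad\text{and}\quad\mu_j\,g_{v,j}\,\widehat O_{v,j},\qquad \widehat O_{v,j}=O_{v,j}\prod_{e\subset B_j(v)}\Theta_{e,j}.
\end{align*}
Their supports are $B_r(v)$, $\{v\}$ and $B_j(v)$. A term \emph{crosses} an edge if its support contains both endpoints. Thus a level-$j$ piston on $e$ multiplies every term of stage below $j$ that crosses $e$, and appears in no other term of stage below $j$.

\paragraph{Parameters.}
At level $j$, call a quantity \emph{negligible} if it is at most $C_j^{\ell_j}\ell_j^{-c\ell_j}$. A sum of $C_j^{\ell_j}$ negligible quantities is negligible. No constant $C_j$ below depends on any $\ell_i$, $\lambda_i$ or $\mu_i$. We may therefore take the $\ell_j$ so large and so rapidly increasing that all negligible quantities, and all ratios $C_j/\ell_j$ that occur, are small and tend to zero with $j$.

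Put $a_{v,i}(t)=\sqrt{-1}\,\phi_{v,i}(f_{-t})\phi_{v,i}(f'_{-t})$. Its commutator with any term has norm integrable in $t$, because test functions are Schwartz. Choose $\lambda_j,\mu_j>0$ inductively, so that both are at most $2^{-j}\ell_j^{-\ell_j}e^{-2|B_j(o)|}$ and
\begin{equation}\label{eq:small}
\sum_{X\text{ of stage }j}\ \int_{\mathbb R}\|[X,a_{v,i}(t)]\|\,dt\le2^{-j}\lambda_i\qquad\text{for all }i<j .
\end{equation}
Then Fact~\ref{fact:lr} applies. The terms touching a site have total norm at most $J$, and those of stage at least $j$ have negligible total norm.

\begin{definition}[Phases]
A \emph{phase} is a factor KMS state $\omega$ for $\Phi(h,g)$ such that $\omega(\Theta_{e,i})\to1$ as $i\to\infty$, for every edge $e$.
\end{definition}

In a phase, $\Theta_{e,i}$ is the strong limit of its finite subproducts. So the elementary operators are strongly dense in $\mathcal M$, and their expectations determine $\omega$.

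Let $\widehat W_e$ be the sum of all terms crossing $e$. For $s\in[0,1]$ put $\omega_{e,s}=[\omega^{(s-1)\widehat W_e}]$. This is the state obtained by multiplying those terms by $s$, and $\omega_{e,1}=\omega$.

\subsection{Step 2: Time averages converge}

\begin{lemma}[Ergodicity]\label{lem:ergodic}
Let $\omega$ be a phase. In the thermal system of $\omega_{e,s}$, every $X$ satisfies $\overline X_t\to\omega_{e,s}(X)$ strongly as $t\to\infty$.
\end{lemma}

\begin{proof}
By the mean ergodic theorem, $\overline X_t$ converges strongly to an invariant $Q\in\mathcal M$. Since $\mathcal M$ is a factor, it suffices to show that $Q$ commutes with every $A$ in the single-site list, at every site $v$.

We first make an observation. Suppose $u_n$ are contractions, $\sup_n\|\delta(u_n)\|<\infty$, and $\|[u_n,Y]\|\to0$ for all elementary $Y$. Then
\begin{equation}\label{eq:central}
[u_n,Z]\Omega\to0\qquad\text{for all }Z\in\mathcal M .
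\end{equation}
Indeed, Gaussian smoothing over a short time changes every $u_n$ by at most $\eta$. The smoothed operator acts on $\Omega$ like an element of $\mathcal M'$ of norm at most $C_\eta$. For elementary $Y$ with $\|Y\|\le\|Z\|$, this gives
\[
\|(Z-Y)u_n\Omega\|\le2\eta\|Z\|+C_\eta\|(Z-Y)\Omega\|.
\]
Kaplansky's density theorem now yields \eqref{eq:central}.

Take $i$ with $A_i=A$, and write $a(t)=a_{v,i}(t)$. By invariance of $Q$ and \eqref{eq:central},
\[
\|[Q,\alpha_t(a(t))]\Omega\|=\|[Q,a(t)]\Omega\|\longrightarrow0\qquad(t\to\pm\infty).
\]
Since $\Omega$ is separating, $Q$ commutes with $\int_{\mathbb R}\frac d{dt}\alpha_t(a(t))\,dt$. In this derivative the free motion cancels. The level-$i$ reservoir coupling contributes
\[
-2\lambda_i\,\gamma(t)\,\alpha_t\big(A\,\phi_{v,i}(f'_{-t})\big),\qquad\gamma(t)=\langle f,f_{-t}\rangle .
\]
By \eqref{eq:small}, all other terms contribute at most $2^{-i}\lambda_i$ to the integral.

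Let $i\to\infty$ through indices with $A_i=A$. Put $u_i=\phi_{v,i}(f')$, a unitary, and $A_\gamma=\int\gamma(t)\alpha_t(A)\,dt$. The terms involving reservoir $i$ have total norm tending to zero, so $\|\alpha_t(\phi_{v,i}(f'_{-t}))-u_i\|\to0$ for each $t$. Hence $\|[Q,A_\gamma u_i]\|\to0$.

Applying \eqref{eq:central} to $Q$, and then to $[Q,A_\gamma]$, gives $u_i[Q,A_\gamma]\Omega\to0$. So $[Q,A_\gamma]=0$, and the same holds for all time translates of $A_\gamma$. Convolution with the Gaussian $\gamma$ is injective on bounded continuous functions, so $[Q,A]=0$.
\end{proof}

\subsection{Step 3: Writing a phase on a finite graph}

A \emph{Schreier graph} is a finite set with $d$ permutations. A labeling of its vertices, viewed from a uniformly random vertex, pulls back to a translation-invariant random labeling of $T$. Labelings \emph{converge locally} if these pullbacks converge in law.

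\begin{proposition}[Classical labels for a phase]\label{prop:labels}
Let $G_n$ be $D_n$-tree-like Schreier graphs with $D_n\to\infty$, carrying Hamiltonians $H_n$ as in Theorem~\ref{thm:tree}. After passing to a subsequence, there is a random triple $(h,g,\omega)$ with the following properties.
\begin{enumerate}
\item Almost surely $\omega$ is a phase for $\Phi(h,g)$, and $\E\,\omega(h_o)\le\lim_n\lmin(H_n)+2\eps$.
\item There are random labelings of $G_n$, extending the labeling by the terms of $H_n$, that converge locally to $(h,g,y)$, where $y_{v,j}=\omega(\widehat O_{v,j})$.
\end{enumerate}
\end{proposition}

Note that $y$ determines $\omega$ in a Borel way. Indeed, $\omega(O)$ is the limit of $y_{o,j}$ along the indices with $O_j=O$.

\begin{proof}
Let the $g_{v,j}$ be independent with a density whose square root is smooth and supported in $[-1,1]$. Put the enlarged system on $G_n$, omitting terms whose balls are not trees. Let $\Phi_n(g)$ be the sum of the terms, and let $\omega_{n,g}=[(\varphi^{\otimes G_n})^{\Phi_n(g)}]$.

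\emph{The limit.} Up to negligible terms, a level-$j$ piston is coupled by $V(x)=s(x)W+U(s(x))$, where $\|W\|\le J$. By Lemma~\ref{lem:piston}, its strength differs from $1$ with probability at most $C/m_j$, with $C$ independent of $M$. Thus
\begin{equation}\label{eq:on}
\omega_{n,g}(1-\Theta_{e,i})\le C\sum_{j>i}j/m_j ,
\end{equation}
and the same bound holds in $\varphi$.

In the variational principle of Fact~\ref{fact:pert}, take the trial state that is a ground state on the qudits and $\varphi$ on everything else. Its relative entropy is $\log q$ per site. The terms of positive stage have norm at most $1$ per site. For $M$ large this gives
\[
\omega_{n,g}(H_n)\le\lmin(H_n)+\frac{2+\log q}\beta+\frac CM+o(1)\le\lmin(H_n)+2\eps+o(1).
\]

Pull back the terms, the fields and the state from the largest tree ball around a random vertex, and extend them arbitrarily to $T$. By compactness, a subsequence converges in law to a triple $(h,g,\bar\omega)$. By Fact~\ref{fact:lr}, the KMS condition passes to the limit. Draw $\omega$ from the unique decomposition of $\bar\omega$ into factor states. By \eqref{eq:on} and monotone convergence, $\omega$ is almost surely a phase. This proves the first claim.

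\emph{The measurement.} For the second claim, a diagonal argument lets us consider only stages up to a fixed $j_0$. Let $\iota$ range over the pairs $(v,j)$ with $j\le j_0$. Sample the other fields classically, and hold the fields $g_\iota$ in superposition:
\[
\Xi(g)=\sqrt{\varrho(g)}\;\Omega^{\Phi_n(g)}/\|\Omega^{\Phi_n(g)}\| ,
\]
where $\varrho$ is their joint density. Let $P_\iota=-i\,\partial/\partial g_\iota$. By Fact~\ref{fact:pert}, $\|P_\iota\Xi\|$ is bounded uniformly in $n$.

Conjugation by $e^{it(\mathcal L+\Phi_n(g))}$ fixes $g_\iota$ and, by Duhamel's formula, sends $P_\iota$ to
\[
P_\iota(t)=P_\iota-\mu_j\int_0^t\alpha_s(\widehat O_\iota)\,ds .
\]
For each $\iota$, add an oscillator in its vacuum state, with position $Q'_\iota$ and momentum $P'_\iota$. Define
\[
\hat g_\iota=g_\iota+\frac{Q'_\iota}{\sqrt{\mu_jt}},\qquad\hat y_\iota=-\frac{P_\iota(t)}{\mu_jt}+\frac{P'_\iota}{\sqrt{\mu_jt}} .
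\]
These are conjugates, by one unitary, of mutually commuting linear combinations of canonical operators. We measure all of them, clip the outcomes to $[-1,1]$, and use the results as labels.

\emph{The law of the outcomes.} Fix real coefficients $a_\iota,a'_\iota$, supported on finitely many indices near the root. Put
\[
X=\sum a_\iota\widehat O_\iota,\qquad Y=\sum(a_\iota\hat y_\iota+a'_\iota\hat g_\iota),\qquad Z=\overline X_{t_0}+\sum a'_\iota g_\iota .
\]
For $s\in[0,1]$ we have $\|P_\iota e^{isZ}\Xi\|=O(1+t_0)$, uniformly in $n$. Hence
\[
\|(e^{iY}-e^{iZ})\Xi\|\le\int_0^1\|(Y-Z)e^{isZ}\Xi\|\,ds\le\int_0^1\big\|(\overline X_t-\overline X_{t_0})e^{is\overline X_{t_0}}\Xi\big\|\,ds+o_{t\to\infty}(1).
\]
Average over the root, let $n\to\infty$ using Fact~\ref{fact:lr}, and then let $t\to\infty$ using Lemma~\ref{lem:ergodic}. The limit of the right side is at most
\[
\big(\E\,\|\omega(X)-\overline X_{t_0}\|_\omega^2\big)^{1/2}.
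\]
As $t_0\to\infty$, this tends to zero and $\omega(e^{iZ})$ tends to $\exp(i\sum(a_\iota y_\iota+a'_\iota g_\iota))$. The same calculation applies with a continuous local function of $h$ inserted. So the characteristic functions converge, and taking $t\to\infty$ slowly with $n$ proves the second claim.
\end{proof}

\section{Preparing a Phase in Constant Time}\label{sec:prepare}

A \emph{quench} on $T$ gives each vertex a register containing one output qudit. It prepares a product state of the registers and evolves it for a fixed time, under on-site Hamiltonians and interactions of bounded norm and range. For now, the registers may be infinite-dimensional.

\begin{proposition}[Preparing a phase]\label{prop:quench}
For each large $j$ there is a quench, with time, range and interaction norms bounded in terms of $j$, whose data are equivariant Borel functions of $(h,g,\omega)$ and of independent random marks on the vertices. For every phase $\omega$, its output $\rho_j$, averaged over the marks, satisfies
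\[
\limsup_{j\to\infty}|\rho_j(h_o)-\omega(h_o)|\le\eps .
\]
\end{proposition}

Fix a phase $\omega$ and a level $j$, and write $\ell=\ell_j$ and $m=m_j$. The notation $o(1)$ refers to $j\to\infty$. Let $\theta>0$ be a small constant, chosen in Lemma~\ref{lem:flip}.

For each edge $e$, let $U_e$ be the first listed polynomial that satisfies
\begin{equation}\label{eq:flat}
|U_e'(s)+\omega_{e,s}(\widehat W_e)|\le\theta\qquad\text{for all }s\in[0,1].
\end{equation}
One exists by the Weierstrass theorem. If its index exceeds $j$, use $U_1$ instead. For each fixed edge, \eqref{eq:flat} then holds for all large $j$.

The piston $(e,j,U_e)$ is \emph{active}. We regard it as sitting on the edge $e$, and denote its strength by $s_e$. All other pistons are just parts of the sites. Terms of stage below $j$ are \emph{main}, and the others are \emph{minor}. The main terms crossing $e$ sum to $s_eW_e$, where $\|W_e\|\le J$.

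\subsection{Step 1: Sharing a piston between two copies}

Let $e=uw$. Delete the main terms crossing $e$, the minor terms touching $u$ or $w$, and the active piston of $e$. By Fact~\ref{fact:factor}, the remaining state is a product $\psi=\psi_{\mathrm{left}}\otimes\psi_{\mathrm{right}}$ over the two half-trees.

For a letter $\sa$, couple a particle on $\mathbb Z$ to $\psi$ by $V(x)=sW_e+U_e(s)$, where $s=\sa(x/\ell)$. Define the weight of a block by $z_\sa=\sum_{x=1}^\ell\|\xi_x\|^2$. By Lemma~\ref{lem:piston}, $c\ell\le z_\sa\le C\ell$. Put
\begin{equation}\label{eq:deficit}
\begin{aligned}
d_0&=m_0(z_0+z_1)-(z_\dn+z_\up),\\
d_1&=m(z_0+z_1)-(z_\dn+z_\up)-2(m'-4)z_1,
\end{aligned}
\end{equation}
where $m'$ is the largest integer for which $d_1>0$. As $m_0$ is a large constant,
\begin{equation}\label{eq:mprime}
0<d_0,d_1\le C\ell,\qquad \frac{m'}m=\frac{z_0+z_1}{2z_1}+O(1/m).
\end{equation}

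\begin{definition}[Links]
A \emph{link} over $e=uw$ joins two copies $u_1,u_2$ of $u$ to two copies $w_1,w_2$ of $w$. It has a single piston. The position of this piston determines a pairing, either $\Pi=+1$ for $\{u_1w_1,u_2w_2\}$ or $\Pi=-1$ for $\{u_1w_2,u_2w_1\}$. It also determines the strengths $s_1,s_2$ of the pairs containing $u_1$ and $u_2$. Consider the word in pairs of letters
\[
\mathsf w=(0,\up)\,(\up,1)\,(1,1)^{m'-4}\,(\dn,1)\,(0,\dn).
\]
The set of positions has the following components.
\begin{enumerate}
\item A ring that reads $\mathsf w$ with $\Pi=+1$, and then $\mathsf w$ with $\Pi=-1$.
\item A second such ring, with the two coordinates of $\mathsf w$ interchanged.
\item For each $\sa\in\{0,1\}$ and each pairing, an isolated point with $s_1=s_2=\sa$. It has weight $\ell d_\sa/z_\sa$ in the trace.
\end{enumerate}
The piston's algebra is the direct sum of the matrix algebras of the components. Its Hamiltonian is $K+U_e(s_1)+U_e(s_2)$, with $K=0$ on the isolated points.
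\end{definition}

The pairing changes only where both strengths vanish, and at most one strength varies at a time. Exchanging $w_1$ and $w_2$ is a symmetry of the link, implemented on the rings by a half turn. Exchanging $u_1$ and $u_2$ is also a symmetry, implemented by a half turn and an exchange of the rings.

\begin{definition}[Expansions]
An \emph{expansion} consists of copies of vertices of $T$. For each edge $e$ at $v$, every copy of $v$ belongs either to one ordinary copy of $e$ or to one link over $e$. The incidence graph between vertices and edges or links must be a tree, and there must be finitely many links.

Given the positions of the link pistons, the pairings split an expansion into \emph{sheets}. Each sheet is a copy of $T$ with a strength on every edge, and it carries the main terms with those strengths. A minor term is kept if it touches no vertex of a link.
\end{definition}

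Every expansion has a canonical KMS state $\sigma$, defined as follows. Take a finite subtree of $T$ that lies under all the links. Deleting the terms that touch it turns $\omega$ into a product over its sites, their active pistons, and the remaining branches. Take copies of these factors, together with the weighted traces of the link pistons, and add the missing terms by Fact~\ref{fact:pert}. By the chain rule, the result does not depend on the subtree.

Starting from any one of its vertices, an expansion can be built from $T$ by \emph{insertions}, performed in order of distance. An insertion takes an ordinary edge $u_1w_1$ with no links behind $w_1$. It adds a fresh copy of $T$, and replaces $u_1w_1$ and the corresponding fresh edge $u_2w_2$ by a link. The roles of $u$ and $w$ may be reversed.

\begin{lemma}[Insertions are invisible]\label{lem:insert}
Consider an insertion at $u_1w_1$. Let $X(s)$, for $s\in[0,1]$, be contractions acting on the two sides of this edge but not on its piston. Up to a negligible error, the following are equal:
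\begin{enumerate}
\item the expectation of $X(s_e)$ before the insertion;
\item the expectation after the insertion of $X(s)$, applied to the side of $u_1$ and the side of the vertex paired with $u_1$, where $s$ is the strength of that pair.
\end{enumerate}
This remains true if the side of $u_1$ is any thermal system, coupled across the edge by $s_eW$ with $\|W\|\le J$.
\end{lemma}

\begin{proof}
Delete the minor terms touching the edge, at negligible cost. Define $\Psi_\sa$ in the same way as $z_\sa$, but using the actual two sides and their coupling $W$, and with $\langle\xi_x,X(s)\xi_x\rangle$ in place of $\|\xi_x\|^2$. Letters are constant near the ends of their blocks. So by Lemma~\ref{lem:piston}, the unnormalized expectation before the insertion is, up to a negligible error,
\begin{equation}\label{eq:before}
\Psi_\dn+\Psi_\up+m_0\Psi_0+m\Psi_1 .
\end{equation}

After the insertion, consider a block in which the pair of $u_1$ has letter $\sa$ and the other pair has letter $\sa'$. In either pairing, the other pair is a copy of the system $(\psi,W_e)$. Near the block, the coupling is a sum of operators on the two pairs, and at least one of them is independent of the position. Therefore $\xi_x$ factors over the two pairs up to a negligible error, and the block contributes $\Psi_\sa z_{\sa'}/\ell$. This also holds next to a change of pairing, where all four sides are decoupled and the sides of $w_1$ and $w_2$ are in the same state. Similarly, each isolated point contributes $(\ell d_\sa/z_\sa)\Psi_\sa z_\sa/\ell^2$.

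Seen from any of the four vertices, the two rings contain $\mathsf w$ twice and its transpose twice. The total is therefore $2/\ell$ times
\[
(z_0+z_1)(\Psi_\dn+\Psi_\up)+(z_\dn+z_\up)(\Psi_0+\Psi_1)+2(m'-4)z_1\Psi_1+d_0\Psi_0+d_1\Psi_1 .
\]
By \eqref{eq:deficit}, this expression is $z_0+z_1$ times \eqref{eq:before}. Dividing by the case $X=1$ proves the lemma.
\end{proof}

From now on, expansions have at most $C_j^\ell$ links. We record two consequences. First, insertions have a negligible effect on operators on their near side. Second, let $X$ be a bounded operator on $T$ that involves the active pistons only through their strengths. Let $X^{(v)}$ denote $X$ applied to the sheet through a vertex $v$. Building the expansion from $v$ gives
\begin{equation}\label{eq:sheet}
\sigma(X^{(v)})=\omega(X)+\|X\|\cdot(\text{negligible}).
\end{equation}

Call a tag \emph{flat} if it lies in a block $(1,1)$ of a ring. By Lemma~\ref{lem:piston} and \eqref{eq:mprime}, the tag of any link is flat with probability $1-O(1/m)$.

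\subsection{Step 2: The pairing flips}

We first write the force on a piston as a time derivative, up to a small remainder. Let $\delta_s$ be the generator of the dynamics of $\omega_{e,s}$.

\begin{lemma}\label{lem:coboundary}
For each edge $e$ there is a family $y(s)=\sum_i\chi_i(s)y_i$, independent of $j$, such that
\[
\big\|\widehat W_e-\omega_{e,s}(\widehat W_e)-\delta_s(y(s))\big\|_{\omega_{e,s}}\le\theta\qquad\text{for all }s\in[0,1].
\]
The sum is finite and the real functions $\chi_i$ are smooth. Each $y_i$ is self-adjoint, involves finitely many sites and levels, and is differentiable under the on-site dynamics.
\end{lemma}

\begin{proof}
Fix $s$, and write $X=\widehat W_e$. The operator $y=-\int_0^{t}(1-t'/t)\alpha_{t'}(X)\,dt'$ satisfies $\delta_s(y)=X-\overline X_t$. By Lemma~\ref{lem:ergodic}, it has error at most $\theta/4$ for large $t$.

Now truncate both $X$ and the dynamics in this formula. Keep only the terms inside a large ball, and in them keep only the strength factors of levels at most $i$. By Fact~\ref{fact:lr}, the terms leaving the ball have a small effect on $\delta_s(y)$ in norm, uniformly in $i$. Since $\omega$ is a phase, the truncated terms converge strongly as $i\to\infty$, and so does their finite-volume evolution. We obtain an operator of the required kind with error at most $\theta/2$.

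For a fixed operator the error is continuous in $s$. A partition of unity on $[0,1]$ completes the proof.
\end{proof}

\begin{lemma}[Pistons complete a half turn]\label{lem:flip}
Let $\tau=m\ell$. One can choose $\kappa$, and then $\theta$, so that the following holds for every phase and every fixed edge $e$. For any link over $e$ in any expansion,
\[
\|\alpha_\tau(\Pi)+\Pi\|_\sigma^2\le\eps/b+o(1).
\]
\end{lemma}

\begin{proof}
In this proof, constants in $O(1/\ell)$ may depend on the family $y$ of Lemma~\ref{lem:coboundary}. The constants $C$ do not.

\emph{The length of the ring.} In $\omega_{e,s}$, the tag of the active piston of $e$ lies in a block $1$ with probability $1-O(1/m)$. So, on operators not involving this piston,
\begin{equation}\label{eq:static}
\|\omega_{e,s}-[\psi^{sW_e}]\|=O(1/m).
\end{equation}
Moreover, in the representation of $\omega$ every active strength tends strongly to $1$ as $j\to\infty$, and $W_e\to\widehat W_e$ strongly. By Fact~\ref{fact:pert} and \eqref{eq:flat},
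\[
\Big|\log\frac{z_0}{z_1}\Big|=\Big|\int_0^1\big(U_e'(s)+[\psi^{sW_e}](W_e)\big)\,ds\Big|\le\theta+o(1).
\]
Thus \eqref{eq:mprime} gives $m'/m=1+O(\theta)+o(1)$.

\emph{The force.} The link piston is coupled by $V(x)=\sum_{i=1,2}\big(s_iW_e^{(u_i)}+U_e(s_i)\big)$. Write $\dot s_i$ for the derivative of $s_i$ with respect to $x/\ell$, and set $\dot s_i=0$ on the isolated points. The corresponding derivative of $V$ is
\[
F=\sum_{i=1,2}\dot s_i\,\big(W_e+U_e'(s_e)\big)^{(u_i)} .
\]
Take a finite subtree that contains $e$ and the support of $y$. Let $S$ be the product of the active strengths on its edges other than $e$. Let $\delta'$ be the generator without the minor terms and without the hopping of active and link pistons. Define
\[
Y=\sum_i\dot s_i\,\big(S\,y(s_e)\big)^{(u_i)},\qquad Z=W_e+U_e'(s_e)-\delta'\big(S\,y(s_e)\big),\qquad R=\sum_i\dot s_i\,Z^{(u_i)} .
\]
The factors $S$ and $\dot s_i$ vanish wherever a relevant pairing changes. So $Y$ is $O(1/\ell)$-Lipschitz in the positions of the boundedly many pistons on which it depends. Its commutators with their hopping operators are therefore $O(1/\ell)$, and
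\begin{equation}\label{eq:force}
F=\delta(Y)+R+O(1/\ell).
\end{equation}

We bound $R$. Let $Z(s)$ be $Z$ with $s_e$ set to $s$. As $j\to\infty$, it converges strongly to $\widehat W_e+U'_e(s)-\delta_s(y(s))$, uniformly in $s$. By \eqref{eq:flat}, \eqref{eq:static} and Lemma~\ref{lem:coboundary},
\[
\|Z(s)\|_{[\psi^{sW_e}]}\le2\theta+o(1).
\]
Decompose $\omega$ by the tag of the active piston of $e$. Only the blocks $\dn$ and $\up$ contribute to $\omega(\mathbf 1[0<s_e<1]Z^2)$, up to a negligible error. They have probability at most $C/m$. So Lemma~\ref{lem:piston} bounds this expectation by $C\theta^2/m$ for large $j$. Applying \eqref{eq:sheet} at $u_1$ and at $u_2$ gives
\begin{equation}\label{eq:remainder}
\|R\|_\sigma\le C\theta/\sqrt m .
\end{equation}
Also $R=PR$, where $P$ projects onto the ring blocks other than $(1,1)$, and $\sigma(P)\le C/m$.

\emph{The motion.} Let $E=e^{i\pi x/(m'\ell)}$ on the rings, with the origin at the start of the half where $\Pi=+1$. Let $E=1$ on the isolated points. Put $\nu=E^*KE-K$. On the rings,
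\[
\nu=\kappa\big(p+\tfrac{\pi}{m'\ell}\big)-\kappa(p).
\]
Conjugation by $E$ preserves $V$ and the trace, and changes $K$ by $O(1/\ell)$. By Fact~\ref{fact:pert},
\begin{equation}\label{eq:boost}
\|\sigma(E^*\cdot E)-\sigma\|=O(1/\ell).
\end{equation}

Let $E_t=Ee^{-it\nu}$. The free motion cancels in the derivative of $\alpha_t(E_t)$, which therefore equals $\alpha_t(i[V,E_t])$. For $t\le\tau$, the function $e^{-it\nu(p)}$ has derivatives of each fixed order bounded by $C$. Expanding it in shifts and using Taylor's formula for $V$ gives
\[
i[V,E_t]=\ell^{-1}Fc_t+O(\ell^{-2}).
\]
Here $c_t$ is $E$ times a smooth function of $p$, and $\|c_t\|\le C$. Since $R$ and $V$ are $O(1/\ell)$-Lipschitz in $x$, the operators $[R,c_t]$, $\delta(c_t)$ and $\frac d{dt}c_t$ all have norm $O(1/\ell)$.

Substitute \eqref{eq:force} and integrate. After an integration by parts, the term $\delta(Y)$ contributes $O(m/\ell)$. Hence
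\begin{align*}
|\sigma(E^*\alpha_\tau(E_\tau))-1|&\le\frac1\ell\int_0^\tau|\sigma(E^*\alpha_t(PRc_t))|\,dt+o(1)\\
&\le\frac1\ell\int_0^\tau\|\alpha_t(P)E\|_\sigma\,\|Rc_t\|_\sigma\,dt+o(1)\\
&\le m\cdot\frac C{\sqrt m}\cdot\frac{C\theta}{\sqrt m}+o(1).
\end{align*}
The last line uses \eqref{eq:remainder}, \eqref{eq:boost} and the stationarity of $\sigma$. So $\|\alpha_\tau(E_\tau)-E\|_\sigma\le C\sqrt\theta+o(1)$.

\emph{Conclusion.} To find the marginal state of the link piston, insert this link first. With only this link present, the flat tags are equally likely up to a negligible error. So the marginal is within $o(1)$ of the uniform mixture of the vectors $e^{-K/2}|x\rangle$. In this mixture the position is uniform and the momentum has density $e^{-\kappa}\le e^\pi$.

Let $\eta=\||\kappa'|-1\|_{L^2}$. Since $\tau\nu=\pi(m/m')\kappa'(p)+o(1)$, the operator $e^{-i\tau\nu}$ is close to $-1$ in this state. We obtain
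\[
\|\alpha_\tau(E)+E\|_\sigma\le C_0\eta+C\sqrt\theta+o(1),
\]
where $C_0$ is an absolute constant. By telescoping and \eqref{eq:boost}, the norm $\|\alpha_\tau(E^n)+E^n\|_\sigma$ is at most $|n|$ times this bound, for each fixed odd $n$.

On the rings, $\Pi$ is the square wave in the argument of $E$. Choose a Fej\'er mean of the square wave that is within $\frac14\sqrt{\eps/b}$ of it in $L^2$. This polynomial has only odd powers and depends only on $\eps/b$. Choosing first $\eta$, and then $\theta$, small enough proves the lemma.
\end{proof}

\subsection{Step 3: Splicing private copies}

\begin{proof}[Proof of Proposition~\ref{prop:quench}]
Let $L=C_j\ell$, with $C_j$ so large that, by Fact~\ref{fact:lr}, evolution for time $\tau$ has range $L/2$ up to an error $o(1)$. The \emph{cell} of a vertex $v$ of $T$ is the expansion with a distinguished copy of $v$ and with links exactly at distance at most $L$ from it. The distinguished copy is called \emph{real}, and its qudit is the output at $v$. A cell has at most $C_j^\ell$ links.

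Decompose the state of the cell by the joint tags of the $2d$ links at the real vertex. For each link, record only whether the tag is flat and, if so, its pairing. Call this record the \emph{type} of the link.

A flat link divides the cell into two parts. The \emph{own part} consists of the real vertex, the vertex paired with it, and everything behind these two. The \emph{spare part} is the rest. We use three facts, each valid up to a negligible error.
\begin{enumerate}
\item Given all the types, the spare part and the piston of a flat link are independent of each other and of the own part. The piston is in the uniform mixture of the vectors $e^{-K/2}|x\rangle$, over flat $x$ with the recorded pairing. We call this the \emph{flat state}.
\item The spare part is in the KMS state of an expansion in which this edge is fixed at strength $1$, with no piston and no adjacent minor terms. So is the own part, once the other types are averaged.
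\item For $e=uw$, the spare part of $u$ and the averaged own part of $w$ have the same state within distance $L/2$ of $e$.
\end{enumerate}
The first two follow from Lemma~\ref{lem:piston}, because the coupling is constant near a flat tag. For the third, both expansions arise from a common smaller one by insertions outside this region, so Lemma~\ref{lem:insert} applies.

\medskip\noindent\textbf{The quench.}
\begin{enumerate}
\item Using its mark, each vertex samples the types in its cell and prepares the conditional state. It keeps only the links and their vertices, which form a finite system.
\item If $e=uw$ is flat in both cells, \emph{splice} it. Discard both spare parts and both pistons at $e$. Join the two own parts by one link whose piston is in the flat state, with each own part forming one pair.
\item Evolve for time $\tau$ under the on-site dynamics, the link pistons and the main terms.
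\end{enumerate}
Given the types, the initial state is a product over vertices, where the piston of a spliced edge belongs to its tail. Interactions join only cells at bounded distance. So this is a quench, and its data are equivariant and Borel.

\medskip\noindent\textbf{The initial state is in equilibrium.}
Fix a real vertex $v$. We claim that the spliced system within distance $L/2$ of $v$, averaged over all types, is in the state $\sigma$ of the cell of $v$, up to a negligible error. Here the vertices of each spliced link are named as in the cell nearer to $v$. By the symmetries of a link, this naming does not affect the Hamiltonian.

To prove the claim, start with the cell of $v$ and perform the splices in order of distance from $v$. Consider an edge $uw$, where $u$ is already attached and $w$ is not. Nothing changes unless the edge is flat in both cells. In that case, conditionally on all previously exposed types, the spare part of $u$ is an independent tensor factor. We replace it by the own part of $w$. This is also independent, and after averaging the other types of $w$ it has the same state. The piston is replaced by one in the same flat state. So the averaged state is unchanged.

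We then expose the other types of $w$. By the first fact above, the spare parts at its other flat links are again independent tensor factors, so the induction continues. There are at most $C_j^\ell$ steps, each with negligible error. This proves the claim.

\medskip\noindent\textbf{The output.}
By the choice of $L$, observables near $v$ evolve as they do in the cell of $v$, up to $o(1)$. Since $\sigma$ is stationary, \eqref{eq:sheet} shows that $h_o^{(o)}$ has expectation $\omega(h_o)+o(1)$ at time $\tau$.

Consider an edge $uw$ of $B_r(o)$. It is spliced with probability $1-O(1/m)$. In that case the real copies of $u$ and $w$ start in different pairs, and $\Pi$ has a definite initial value up to a negligible error. In a state where $\Pi$ is definite, the expectation of $(\alpha_\tau(\Pi)+\Pi)^2$ is four times the probability that the pairing at time $\tau$ equals the initial one. Apply the claim at $u$, together with Lemma~\ref{lem:flip}. The real copies of $u$ and $w$ are paired at time $\tau$, except with probability $\eps/(4b)+o(1)$.

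The ball $B_r(o)$ has fewer than $b$ edges. So, except with probability $\eps/4+o(1)$, the sheet through $o$ contains all the real vertices of $B_r(o)$. On this event $h_o^{(o)}$ equals $h_o$ applied to the output qudits, and the event commutes with both operators. Hence $|\rho_j(h_o)-\omega(h_o)|\le\eps/2+o(1)$.
\end{proof}

\section{Trivial Low-Energy States}\label{sec:main}

\subsection{Locally tree-like graphs}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Suppose the theorem fails with error $10\eps$. Then there is a counterexample $(G_n,H_n)$ for each value $D=n$. Their sizes tend to infinity, since states on boundedly many qudits have bounded depth.

\emph{Reduction to Schreier graphs.} Split the edges into at most $2d$ matchings and orient them. Double the number of vertices by adding isolated ones with zero terms. Then extend each oriented matching to a uniformly random permutation. Each permutation has linearly many free targets. So an exploration of bounded depth from a random vertex meets a cycle with probability $o(1)$. We may therefore fix extensions that are $D_n$-tree-like with $D_n\to\infty$. The padding halves all energies. It remains to find states of bounded depth within $5\eps$ of the ground energy along a subsequence.

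\emph{A finite-dimensional quench.} Apply Proposition~\ref{prop:labels}, and let $\lambda=\lim\lmin(H_n)$. By Proposition~\ref{prop:quench} and Fatou's lemma, some fixed $j$ satisfies
\[
\E\,\rho_j(h_o)<\lambda+4\eps .
\]
Each register is a finite tensor product of site algebras and matrix algebras. It is faithfully represented on a separable Hilbert space, on which the on-site dynamics has a self-adjoint generator. Finite-rank density matrices are weak-$*$ dense among its states. By Fact~\ref{fact:lr}, the evolved operator $h_o$ is a norm limit of local operators, so we may approximate the initial states by such density matrices.

Next, compress the on-site generators and the interactions to increasing finite-dimensional subspaces whose union is a core, leaving the output qudits intact. The finite-volume evolutions converge strongly, and Fact~\ref{fact:lr} is uniform in the compression. All approximations can be selected from countable lists, and hence in a Borel and equivariant way. By dominated convergence, the strict inequality persists for a quench whose registers have a fixed finite dimension and whose Hamiltonian terms have a fixed norm bound.

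\emph{Transfer to $G_n$.} The data at a vertex now consist of a density matrix and a Hermitian operator on a ball of fixed radius. They lie in a finite-dimensional compact convex set. They are a Borel function of the labels $(h,g,y)$ and the marks, as seen from that vertex. By Fact~\ref{fact:lr}, the output energy at $o$ is continuous in the data.

Approximate this Borel function in probability by a continuous function of finitely many coordinates. Since the law of the labels is invariant, the strict inequality persists. Apply the continuous function to the labels of $G_n$ from Proposition~\ref{prop:labels}, with independent marks, and omit terms whose balls are not trees. By local convergence and Fact~\ref{fact:lr}, the expected energy is below $\lambda+4\eps$ for large $n$. Fix labels and marks that achieve this.

We now have a product state evolving for bounded time under bounded local terms on a bounded-degree graph. A product formula with a bounded number of steps reproduces the expectation of every $h_v$ to within $\eps/2$. Purifying the initial states and decomposing the gates gives a circuit whose depth does not depend on $n$. This is a contradiction.
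\end{proof}

\subsection{Removing the degree bound}

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
We use the conditioning method of \cite{BH13}. Let $N$ be large and put $\eta=\eps/N$. Call a qudit \emph{heavy} if it lies in more than $\eta^{-k}$ terms. Let $X_v$ be the outcomes of measuring all qudits of a ground state with a fixed informationally complete measurement with $q^2$ outcomes.

Let $Z_1,\dots,Z_N$ be independent random sets, each containing every qudit independently with probability $\eta$. Choose $t$ uniformly from $\{0,\dots,N-1\}$, and put $S=Z_1\cup\dots\cup Z_t$. By the chain rule, every $v$ satisfies
\[
\E\,I(X_v:X_{Z_{t+1}\setminus v}\mid X_{S\setminus v})\le\frac{2\log q}N .
\]

Let $v$ be heavy. Since the girth exceeds $4$, the sets $C\setminus v$ for $C\ni v$ are disjoint. Mark those contained in $Z_{t+1}$, and thin the marks so that each set is marked with probability exactly $\eta^k$. With probability at least $1/2$ some set is marked. A uniformly chosen marked set is then uniform among all these sets, and independent of $S$. Hence
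\[
\E\,\E_{C\ni v}\,I(X_v:X_{C\setminus v}\mid X_{S\setminus v})\le\frac{4\log q}N .
\]

Now measure only the qudits in $S$, and let $\rho$ be the conditional state. A given term meets $S$ with probability at most $k\eps$. For the other terms, Pinsker's inequality and informational completeness give
\[
\E\,\frac1{|\mathcal H|}\sum_{C\cap S=\varnothing}\ \sum_{\text{heavy }v\in C}\|\rho_C-\rho_v\otimes\rho_{C\setminus v}\|_1=O_{k,q}(N^{-1/2}).
\]
Replace every heavy qudit by an independent copy of its marginal. For large $N$, the expected energy of the result is at most $\lmin(H)+(2k+1)\eps$.

So we can fix a product state on the heavy qudits such that the induced Hamiltonian on the others has ground energy at most this value. Its factor graph has bounded degree and girth at least $D$, and at most $(k+1)|\mathcal H|$ vertices after removing unused qudits. Put a dummy qudit on each term vertex and apply Theorem~\ref{thm:tree} with $r=1$. Rescaling $\eps$ completes the proof.
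\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:marginals}]
At most $2^Dn$ qudits influence the output of a depth-$D$ circuit. So the mixtures of $D$-trivial states form a compact convex set. By trace-norm duality and the minimax theorem,
\[
\min_\sigma\frac1n\sum_v\|\sigma_{B_r(v)}-\rho_{B_r(v)}\|_1=\max_{\|h_v\|\le1}\ \min_\sigma\ \frac1n\sum_v\tr\big(h_v(\sigma-\rho)\big).
\]
The right side is at most $\eps$ by Theorem~\ref{thm:tree}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:np}]
The witness is the circuit for error $\eps/4$, with its gates specified to sufficient constant precision. Each term has a light cone of bounded size. So the verifier can compute the energy to within $\eps/4$ in polynomial time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
In the first model, delete the terms that touch a qudit of degree above a large constant. With high probability this removes at most an $\eps/10$ fraction of the terms. The expected number of cycles of each fixed length is bounded, so Theorem~\ref{thm:tree} applies to the remaining factor graph.

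In the second model, first delete the terms whose norm exceeds a large constant. By the law of large numbers, their total norm is at most $\eps|\mathcal H|/10$ with high probability. Then rescale and use the first case.

In the third model, suppose $|\mathcal H|\ge Cn/\eps^2$ for a large constant $C$. By matrix concentration \cite[Section 2.2]{KN25}, the maximum energy is at most $\frac12+\eps$ with high probability, and some product state has energy at least $\frac12$. If $|\mathcal H|=o(n)$, then with high probability almost all terms are disjoint from all others, and each of these can be optimized separately. For the intermediate densities, apply the first case to $-H$, with one degree cutoff for all $\zeta\le C/\eps^2$.
\end{proof}

\end{document}
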